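\documentclass[leqno,letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\sB}{\mathsf B}
\newcommand{\eps}{\epsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{Universality for Polluted Bootstrap Percolation\\ in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sites of the square lattice are initially occupied with probability $p$, and square obstacles of a fixed size are placed with density $q$. Occupation spreads around the obstacles by an arbitrary critical bootstrap rule. For every such rule and every large enough obstacle size, we determine up to a constant factor the value of $q$ at which the final density falls from $1$ to $0$. It is $p^\gamma/(\log p^{-1})^\delta$, where the integer $\gamma$ and the power $\delta$ are read off from the stable directions and their difficulties. Exactly five powers occur: $\delta=0$, $1$, $5/4$, $4/3$ and $2$.
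\end{abstract}

\section{Introduction}

An {\it update family} $\cU$ is a finite collection of finite nonempty subsets of $\bZ^2\setminus\{0\}$, called rules. In the polluted model, each site is a {\it seed} with probability $p$ and a {\it center} with probability $q$, all independently. The square of $\ell^\infty$-radius $h$ around a center is an {\it obstacle}, and its sites are {\it closed}. Seeds that are not closed are initially occupied. Occupied sites stay occupied, and a site $x$ that is not closed becomes occupied once $x+U$ is occupied for some rule $U$. The final density $\phi(p,q)$ is the probability that the origin is eventually occupied.

For $q=0$ there is a general theory. Bollob\'as, Smith and Uzzell \cite{BSU} divided update families into supercritical, critical and subcritical ones (see also \cite{BBPS}). Bollob\'as, Duminil-Copin, Morris and Smith \cite{BDMS} then found the metastability threshold of every critical family up to a constant factor. A similar classification, including logarithmic corrections, is known for kinetically constrained models \cite{HM}.

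For $q>0$, the known scalings concern particular rules. With $h=0$, Gravner and McDonald \cite{GM} showed that the two-neighbor rule has its transition at $q$ of order $p^2$. Gravner, Holroyd, Lee and Sivakoff \cite{GHLS} showed that the modified rule has it at $p^2/\log p^{-1}$, up to a power of $\log\log p^{-1}$. Nearest-neighbor rules in higher dimensions are treated in \cite{GH,GHS,DYZ}, and the variant with large obstacles comes from \cite{GHS}. Work of Ghosh on more general planar rules is cited in \cite{GHLS}. We have not been able to consult it, but we know of no earlier determination of even the power of $p$ for general critical families. Here we find both the power of $p$ and the power of the logarithm.

We first recall some notions from \cite{BSU,BDMS}. Directions are identified with angles. Let $H_u=\{x:\langle x,u\rangle<0\}$, and let $[A]$ be the set eventually occupied from $A$ when there are no obstacles. A direction $u$ is {\it stable} if $[H_u]=H_u$. The stable directions form a finite union of isolated points and closed arcs, with rational endpoints. We assume throughout that $\cU$ is {\it critical}: every open semicircle contains a stable direction, and some semicircle contains only finitely many. For rational $u$, let
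$$a(u)=\min\{|Z|: [H_u\cup Z]\setminus H_u\text{ is infinite}\}.$$
The {\it difficulty} $\alpha(u)$ is $0$ if $u$ is unstable, $a(u)$ if $u$ is an isolated stable direction, and $\infty$ otherwise. Let $\alpha$ be the minimum, over open semicircles, of the largest difficulty in the semicircle. The family is {\it balanced} if some closed semicircle contains no difficulty above $\alpha$. Otherwise there is a unique pair $\pm u_0$ whose difficulties both exceed $\alpha$, and we call it the {\it axis}.

For $u=\pm u_0$, let $\theta(u)=a(u)$ if $u$ is isolated and $\theta(u)=\alpha+a(u)$ if not. Put
$$\beta=\begin{cases}\alpha&\text{if $\cU$ is balanced,}\\ \min\{\theta(u_0),\theta(-u_0)\}&\text{otherwise,}\end{cases}\qquad\qquad\gamma=\alpha+\beta.$$

The power of the logarithm needs more vocabulary. A stable direction $v$ off the axis (in the balanced case, any stable direction) is {\it weak}, {\it marginal} or {\it strong} according as $\alpha(v)<\alpha$, $\alpha(v)=\alpha$ or $\alpha(v)>\alpha$. A direction on the axis is marginal if $\alpha(v)=\beta$, and strong otherwise. Marginal and strong directions are {\it hard}. The {\it class} $\bar v$ of a hard direction is $v$ itself if $\cU$ is balanced or $v=\pm u_0$. Otherwise it is the direction perpendicular to $u_0$ that is nearer to $v$. Hard directions $v,v'$ are {\it transverse} if $\bar v\ne\pm\bar v'$.

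A {\it cap} is a closed arc of length at most $\pi$ with stable endpoints. A hard direction in a cap is {\it long} there if it is strong or is not an endpoint. A cap is {\it double} if two transverse directions are long in it. Let $G_2$ consist of the classes of the strong directions and of the members of such pairs. Let $G_1\supset G_2$ consist of the classes of directions that are long in a cap which also contains a transverse direction. We set
\begin{itemize}
\item[(D0)] $\delta=0$ if $G_1$ misses some closed semicircle;
\item[(D1)] $\delta=1$ if $G_1$ meets every closed semicircle but $G_2$ misses one;
\item[(D2)] $\delta=2$ if $G_2$ meets every open semicircle.
\end{itemize}

In the remaining {\it borderline} case, $G_2$ contains two opposite classes $\pm e$, the {\it sides}, and misses an open semicircle between them. That semicircle contains exactly one class $f$, since two would lie in a double cap. Hard directions with class in the opposite open semicircle are {\it backward}. Consider one side $e$, and reflect the plane if necessary so that $f<e$. The side is {\it open} if some cap $[s,t]$ has a direction of class $f$ in its interior and has $\bar t=e$. A {\it ladder} consists of such a cap, a cap $[s',t']$ with $\bar s'=f$, and a strong or backward direction $b\in[s',t']$. If $b=s'+\pi$, we also require $a(b)\ge a(s')$. The ladder is {\it fast} if $b$ is long in $[s',t']$. We set
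\begin{itemize}
\item[(D3)] $\delta=4/3$ if some side has a fast ladder, $\delta=5/4$ if there is a ladder but no fast one, and $\delta=1$ if there is no ladder.
\end{itemize}
Our results are as follows.

\begin{theorem}\label{thm:ub}
For every critical family there are constants $h_0$ and $C$ such that, if $h\ge h_0$ and
$$q\ge C\,\frac{p^\gamma}{(\log p^{-1})^\delta},$$
then $\phi(p,q)\to0$ as $p\to0$.
\end{theorem}

\begin{theorem}\label{thm:lb}
For every critical family and every $h\ge0$, if
$$q=o\left(\frac{p^\gamma}{(\log p^{-1})^\delta}\right),$$
then $\phi(p,q)\to1$ as $p\to0$. When $\delta<2$, it suffices that $q\le c\,p^\gamma/(\log p^{-1})^\delta$ for a small constant $c>0$.
\end{theorem}

For centrally symmetric families, $\gamma$ is the sum of the two largest difficulties of nonparallel directions. For them, $\delta=1$ if there are four stable directions and $\delta=2$ if there are more. Some examples follow. In the last two rows the stable directions are $0,\frac\pi2,\frac{3\pi}4,\pi,\frac{5\pi}4,\frac{3\pi}2$.
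\begin{center}
\begin{tabular}{l|c|c}
family & $\gamma$ & $\delta$\\ \hline
three stable directions, each of difficulty $1$ & 2 & 0\\
two-neighbor rule, standard or modified & 2 & 1\\
anisotropic rule (three of $\pm e_1,\pm2e_1,\pm e_2$) & 3 & 1\\
three-neighbor rule on the triangular lattice & 2 & 2\\
Duarte rule (two of $-e_1,\pm e_2$) & 3 & 2\\
six directions, each of difficulty $1$ & 2 & 4/3\\
the same, but $0$ and $\pi$ have difficulty $2$ & 3 & 5/4
\end{tabular}
\end{center}
Any finite set of rational directions that meets every open semicircle, with any positive difficulties, comes from some family. For consecutive directions $u,v$, take as a rule the sites of $H_u\cap H_v$ in a large ball, the first $\alpha(u)$ sites of $u^\perp\cap H_v$, and the first $\alpha(v)$ sites of $v^\perp\cap H_u$. So all five values of $\delta$ occur.

The logarithms have the same origin as the one in \cite{GHLS}. An edge of the unoccupied region that ends on the side of a thin spike, rather than at an obstacle, can be chosen among many parallel lines. The best choice is longer than a typical one by a factor of order $\log p^{-1}$. This explains $\delta=1$ and $\delta=2$. In the borderline case, such edges are available in the decisive direction only at rare clusters of two or three obstacles, and this produces the fractions.

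Theorem~\ref{thm:lb} covers single-site pollution. For the modified rule it removes the $\log\log$ factor left open in \cite{GHLS}. Theorem~\ref{thm:ub} does need large obstacles: for the two-neighbor rule with $h=0$ it is false, by \cite{GM}. We do not determine the scaling of general families for $h=0$. It does lie between two powers of $p$, because single closed sites of density $q$ dominate obstacles of $n$ sites with density $(q/n)^n$.

After a short preparatory section, we prove Theorem~\ref{thm:ub} in Section~\ref{sec:ub} and Theorem~\ref{thm:lb} in Section~\ref{sec:lb}.

\section{Growing along a line}

The tools in this section are adapted from \cite{BSU,BBPS,BDMS}. Write $\Lambda=\log p^{-1}$ and assume that $p$ is small. The constants $c,C$ may change from line to line.

Fix a finite set $\cQ$ of rational directions that contains every direction perpendicular to a site of a rule, and whose gaps are shorter than $\pi/2$. No site of a rule changes sides as the direction moves through an open gap $(u,v)$. Hence the gap is entirely stable or entirely unstable, and the following hold.
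\begin{itemize}
\item[(Q1)] If the gap is unstable, some rule lies in $\overline H_u\cap\overline H_v$.
\item[(Q2)] If the gap is stable and $u',v'\in[u,v]$, then the union of a translate of $H_{u'}$ and a translate of $H_{v'}$ does not grow. We call its complement a {\it stable wedge}.
\end{itemize}
It follows that $a(v)=\infty$ exactly when $v$ is interior to a stable arc. In that case, $H_v\cup Z$ can be enclosed, up to a finite set, by two applications of (Q2). Otherwise a long segment spreads along the boundary of $H_v$, by (Q1).

\begin{lemma}\label{lem:small}
Fix $k$ and a rational stable direction $v$. There is a $\rho$ such that $[H\cup Z]\setminus H$ lies within distance $\rho$ of $Z$ whenever $|Z|\le k$ and either $H=\emptyset$, or $H$ is a translate of $H_v$ and $|Z|<a(v)$.
\end{lemma}

\begin{proof}
Use induction on $|Z|$. If $Z$ splits into two parts that are far enough apart, they do not interact. Otherwise $Z$ has one of finitely many shapes, and each has a finite closure because $\cU$ is critical. Up to translation, there are finitely many positions in which this closure interacts with $H$. In each of them the growth is finite, since $|Z|<a(v)$.
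\end{proof}

\begin{lemma}\label{lem:help}
Let $v\in\cQ$ have $a(v)<\infty$. There are a set $Z_v$ of $a(v)$ sites, a nonzero lattice vector $g_v\perp v$, and a constant $r$ with the following property. Let $j\ge0$, and let $z+Z_v$ consist of seeds. Suppose that within distance $r$ of the segment $[z,z+jg_v]$ no site is closed and all of $z+H_v$ is eventually occupied. Then $z+jg_v$ is eventually occupied.
\end{lemma}

\begin{proof}
This is clear if $v$ is unstable. Otherwise, choose $Z$ with $|Z|=a(v)$ and $W=[H_v\cup Z]\setminus H_v$ infinite. The set $W$ lies in a strip, which we cut into congruent pieces wider than the range of the rules. For a piece far from $Z$, the part of $W$ beyond it lies in the closure of $H_v$ and the part of $W$ inside it. Some nonempty pattern repeats, so there are a finite nonempty $Z'\subset W$ and a vector $g_v$ with $Z'+g_v\subset[H_v\cup Z']$. This inclusion and the inclusion $Z'\subset W$ each use only finitely many sites. Take $Z_v=Z-z'$ for some $z'\in Z'$, and iterate.
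\end{proof}

A segment of a lattice line perpendicular to $v$ is {\it helped} if, in every residue class modulo $g_v$, it contains a site $z$ for which $z+Z_v$ consists of seeds. A segment of length $l$ fails to be helped with probability at most $C\exp(-c\,l\,p^{a(v)})$.

{\it Scaled coordinates} are obtained by multiplying distances along $u_0$ by $p^\alpha$, and distances along $u_0^\perp$ by $p^\beta$. In the balanced case we multiply all distances by $p^\alpha$. In these coordinates the centers have intensity
$$\lambda=qp^{-\gamma}.$$
Paths are oriented, and the {\it normal} of an edge points to its left. For a hard direction or a class $v$, let $\tau(v)$ be $\bar v$ rotated by $-\pi/2$. An edge with hard normal $v$ has scaled direction $\tau(v)+O(p)$. If an edge with normal $v$ has length $p^{-a(v)}$, then its scaled length is of order $1$ when $v$ is marginal. It is $O(p)$ when $v$ is weak or unstable, and at least $c/p$ when $v$ is strong and isolated.

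\section{Walling off the origin}\label{sec:ub}

By monotonicity we may take $\lambda=C_*\Lambda^{-\delta}$, with $C_*$ a large constant. We use three independent fields of centers, each of density $q/3$. Everything takes place in the box of radius $p^{-5\gamma-2}$. Put $k=10\gamma+5$. For any fixed $m$, with high probability
\begin{equation}\label{eq:sparse}
\text{no ball of radius $m$ in the box contains more than $k$ seeds.}
\end{equation}
We will use finitely many directions, which may all be taken rational. Let $\rho$ serve for all of them in Lemma~\ref{lem:small}. Take $m$ large in terms of $k$, $\rho$ and $\cU$, and then take $h$ large in terms of $m$.

An edge with stable normal $v$ is {\it safe} if every ball of radius $5m$ centered on it contains fewer than $a(v)$ seeds. By the Harris inequality, an edge of length $l\ge1$ is safe with probability at least $\exp(-Clp^{a(v)})$. A {\it wall} is a simple polygonal path on which every point $y$ satisfies one of the following.
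\begin{itemize}
\item[(W1)] All sites in the ball $B(y,m)$ are closed.
\item[(W2)] Within $B(y,3m)$, the path consists of one safe edge or two adjacent safe edges. If they make a left turn, then they bound a stable wedge and this ball contains no seeds.
\end{itemize}

\begin{lemma}\label{lem:wall}
Assume \eqref{eq:sparse}. If a counterclockwise closed wall bounds a region $P$, then every site of $P$ that is ever occupied lies within distance $\rho$ of a seed.
\end{lemma}

\begin{proof}
Let $z$ be an earliest counterexample, and apply the definition at the point of the wall nearest to $z$. Since $z$ is not closed, there is a set $W\ni z$ with $W\cap B(z,m)\subset P$, of one of three kinds. It is the plane, or a half-plane bounded by a safe edge, or a stable wedge with no seeds in $B(z,m)$.

By \eqref{eq:sparse}, the ball $B(z,m/2)$ contains an annulus around $z$ that is wider than the range of the rules and farther than $\rho$ from all seeds. No site of $W$ in this annulus is occupied before $z$. Therefore $z\in[W^c\cup Z]$, where $Z$ is the set of seeds in $B(z,m)$. This contradicts Lemma~\ref{lem:small} or (Q2).
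\end{proof}

We need the following standard estimate for oriented percolation; see \cite{Dur}.

\begin{lemma}\label{lem:op}
Fix $\eta>0$ and a range of dependence. In a finitely dependent site percolation on $\bZ^2$ of density close enough to $1$, for all $n$ and $w\ge2$, an open oriented path joins $(0,0)$ to $(n,n)$ within $\{|i-j|\le w\}$ with probability at least $1-\eta-n2^{-w}$.
\end{lemma}

\begin{proof}
By \cite{LSS} we may assume independence. If the origin is open and there is no path, then the set of reachable sites is bounded by a contour that runs from above the diagonal to below it. At least half of the edges of this contour border sites that are not open. There are at most $Cl3^l$ such contours of length $l<w$, and at most $Cn3^l$ of length $l\ge w$.
\end{proof}

We design walls at a coarser level. A {\it sketch} is a polygonal path whose edges are labeled by hard directions and whose left turns occur at centers. Each left turn is assigned a cap containing the labels of both its edges, and no edge has left turns at both ends. The normal of an edge is its label $v$, unless $v$ is the end of a stable arc. In that case the normal is tilted into the arc by the angle $\kappa p^{a'}$. Here $\kappa$ is a constant, $a'=3/4$ off the axis, and $a'=\min\{a(v),\beta-\alpha+1/2\}$ on it.

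The scaled direction of the edge is then $\tilde\tau(v)=\tau(v)+O(p^{1/2})$, with one exception. If $v$ is on the axis, ends a stable arc and has $\theta(v)=\beta$, then $\tilde\tau(v)=\tau(v)+\kappa\tau(v')+o(1)$, where $v'$ is interior to the arc. We then call $v$ {\it drifting}.

The {\it allowance} of an edge is $\Lambda^3$ if its label is strong. It is $1$ if its label is marginal and is an endpoint of the cap at the edge's left turn. In all other cases it is $\Lambda$.

\begin{lemma}\label{lem:sketch}
For every $\eta>0$ there are $\eps>0$ and $\kappa$ with the following property. Fix a sketch in which adjacent labels are transverse. Assume that the scaled lengths of edges, and the scaled distances between nonadjacent edges, are bounded below. Assume also that each scaled length is at most $\eps$ times the allowance.

Then to each edge we can associate an event of probability at least $1-\eta$, determined by the seeds within scaled distance $o(1)$ of the edge. If all these events occur, there is a wall within scaled distance $o(1)$ of the sketch.
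\end{lemma}

\begin{proof}
At a center with cap $[s,t]$, draw a {\it spike}: an incoming edge with normal $s$ and an outgoing edge with normal $t$, both of length $p^{-1/2}$. Place their tips $10m$ apart and join the tips inside the obstacle. With high probability there are no seeds near the spike.

Let $v<v'$ be the labels at this center. If $v=s$, the incoming edge of the sketch prolongs the first side of the spike. Otherwise we translate it so that it ends, with a right turn, on the outer half of that side. We treat the outgoing edge in the same way. The two halves of the resulting path lie in sectors at the center with disjoint interiors, so they do not cross. All edges move by $O(p^{-1/2})$, and we ask for safety of their prolongations by a large multiple of $p^{-1/2}$. There are three cases.

First, suppose that the allowance is $1$, or that the label is strong and does not end an arc. Then any fixed position of the edge is safe with probability at least $1-C\eps$.

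Second, suppose that the allowance is $\Lambda$. Then there are $cp^{-1/2}$ well-separated positions for the edge. They are safe independently, each with probability at least $p^{C\eps}$. If $C\eps<1/4$, one of them is safe with high probability.

Third, suppose that the label $v$ ends a stable arc. We replace the edge by a staircase. Its flat pieces have normal $v$ and length of order $\eps p^{-a'}$. Its risers have a large constant length and a fixed normal in the adjacent stable gap, so they are always safe. Since $a'\le a(v)$, a flat piece is safe and has no seeds near its ends with probability at least $1-C\eps$. Apply Lemma~\ref{lem:op} with $w=\Lambda^2$, the two lattice steps being a flat piece with one riser and a flat piece with two. The average slope determines $\kappa$, and a slight adjustment of the lengths makes the staircase join the required points. It may begin and end with flat pieces, which are much longer than $p^{-1/2}$. So it attaches to its neighbors just as a straight edge does.
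\end{proof}

Call a vector $\sigma$ in scaled coordinates {\it feasible} if the following holds for every segment in the box with the direction of $\sigma$. With probability at least $0.9$, a wall runs from near the start of the segment to near its end, staying within scaled distance $\Lambda^6$ of it. The event must be determined by the seeds and the first two fields of centers within this distance.

\begin{lemma}\label{lem:zigzag}
Let $v,v'$ be transverse directions in a cap. Let $x,y\in[c,\Lambda^2]$ be at most the allowances that this cap gives to $v$ and $v'$. If $\lambda xy$ exceeds a large constant, then $x\tilde\tau(v)+y\tilde\tau(v')$ is feasible.
\end{lemma}

\begin{proof}
Assume $v<v'$, and put $X=\eps x\tilde\tau(v)/6$ and $Y=\eps y\tilde\tau(v')/6$. Associate to $(i,j)$ the cell
$$i(2X+4Y)+j(4X+2Y)+[0,1]X+[0,1]Y,$$
and select a center in it if there is one. Join the centers of successive cells by an edge labeled $v'$ followed by an edge labeled $v$. Declare $(i,j)$ open if its cell and both successors contain centers, and the events of Lemma~\ref{lem:sketch} occur for the edges involved.

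This process is finitely dependent. Its density is close to $1$ if first $\eps$ is small and then $\lambda xy$ is large. An open oriented path gives a staircase to which Lemma~\ref{lem:sketch} applies. Now use Lemma~\ref{lem:op} with $w=\Lambda^2$.
\end{proof}

\begin{lemma}\label{lem:ladder}
Let $\delta\in\{5/4,4/3\}$, and let the side $e$ have a ladder, which is fast if $\delta=4/3$. If $C_*$ is large, then $\Lambda^{3-\delta}\tau(e)+\Lambda\tau(f)$ is feasible.
\end{lemma}

\begin{proof}
Use coordinates in which $\tau(e)$ points east and $\tau(f)$ points south. We repeat the last construction with
$$X=\eps\Lambda\tau(f)/6,\qquad Y=\eps\Lambda^{3-\delta}\tau(e)/6.$$
A center is now replaced by a {\it drop}, and an eastward edge by an {\it arm}.

A drop is a piece of a sketch that uses the second field of centers. It begins with a southward edge, whose label has class $f$ and is interior to $[s,t]$. This edge ends at a center $x_1$ with cap $[s,t]$. An eastward edge labeled $t$ and a southward edge labeled $s'$, both of scaled length in $[\eps/2,\eps]$, lead to a center $x_2$ with cap $[s',t']$. From $x_2$ starts an edge labeled $b$.

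If the class $e$ contains a strong direction, then $f$ is on the axis and the ladder can be chosen fast, with $b$ equal to this direction. The edge labeled $b$ is then the entire arm.

Otherwise, as $e\in G_2$ and $f\notin G_2$, there is a double cap in which a direction $v$ of class $e$ and a backward direction $b'$ are long. If $\delta=4/3$, the edge labeled $b$ has length of order $\Lambda^{\delta-1}$ and leads directly into the arm. If $\delta=5/4$, it has length in $[\eps/2,\eps]$. It is then followed by an edge labeled $v$, of length in $[\eps\Lambda/4,\eps\Lambda]$, which ends at a third center $x_3$ carrying the double cap.

A cell is likely to contain a drop. If $\delta=4/3$, split it into $c\Lambda^{4-\delta}$ boxes of bounded size. Each contains a drop, independently, with probability at least $c\lambda^2$. If $\delta=5/4$, split it into $c\Lambda^{3-\delta}$ boxes of dimensions of order $\Lambda\times1$. Each contains a drop with probability at least $c\lambda^3\Lambda^2$. The expected numbers of successful boxes are at least
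$$cC_*^2\Lambda^{4-3\delta}=cC_*^2\qquad\text{and}\qquad cC_*^3\Lambda^{5-4\delta}=cC_*^3,$$
respectively.

Given drops in two successive cells, we build the arm from the first field of centers. We use the construction of Lemma~\ref{lem:zigzag} for $v$ and $b'$, with $x=\Lambda$, $y=\eps'\Lambda^{\delta-1}$ and $w=\Lambda^{1/2}$. The constant $\eps'$ is so small that the arm rises by less than a tenth of the height of a cell. We place the first cell of the arm just after the first drop, and adjust the step so that its last cell comes just before the southward edge of the second drop. A final edge labeled $v$, with right turns at both ends, joins the arm to that edge. Since $\lambda xy=\eps'C_*$, Lemma~\ref{lem:op} shows that this succeeds with probability close to $1$.

The hypotheses of Lemma~\ref{lem:sketch} can fail only at $x_2$, where the labels $s'$ and $b$ may have opposite classes. As $b-s'\le\pi$, these two edges form a wedge or an extended spike, and the neighboring edges leave it on opposite sides. The construction of the wall is therefore unchanged, except when $b=s'+\pi$ ends a stable arc. In that case we keep the edge labeled $b$ straight until it has passed the edge labeled $s'$. This piece is safe with probability at least $1-C\eps$, because $a(b)\ge a(s')$. The same inequality shows that $b$ is not drifting, so the rest of the edge stays clear of the edge entering $x_1$.

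We have again a finitely dependent percolation of density close to $1$, and Lemma~\ref{lem:op} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
We first find at most four feasible vectors which, after a linear change of coordinates and normalization, are close to fixed vectors that positively span the plane. Below, $\eta$ is a small constant, and $C_*$ is chosen last. We use Lemma~\ref{lem:zigzag} freely.

If $\delta=0$, then $\cU$ is balanced. The hard directions meet every open semicircle, so each lies in a cap with a transverse one. Take $x=1$ and $y=\eta$.

Let $\delta=1$ and let $\cU$ be balanced. Then $G_1$ meets every open semicircle. Indeed, otherwise it would contain the endpoints of one, and hence also the hard directions inside it. Take $x=\Lambda$ and $y=1$.

Let $\delta=1$ and let $\cU$ be unbalanced. Use the two caps bounded by the axis, with $x=1$ for $v=\pm u_0$ and $y=\Lambda$ for a hard direction off the axis. After contraction by $\Lambda$ along $u_0$, the four vectors are close to $(\pm1,\pm1)$.

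Let $\delta=2$. It suffices to approximate $\tau(v)$ for classes $\bar v\in G_2$. If $v$ is marginal, use its double cap with $x=\Lambda$ and $y=\eta\Lambda$. If $v$ is strong and not drifting, take $x=\Lambda^2$ and $y=1$. If $v$ is drifting, use the cap bounded by the axis that does not contain the arc of $v$, with $x=\Lambda/\kappa$ and $y=\Lambda$. This cancels the tilt.

Let $\delta\in\{5/4,4/3\}$. Contract by $\Lambda^{3-\delta}$ along $\tau(e)$ and by $\Lambda$ along $\tau(f)$. Lemma~\ref{lem:ladder} gives $\tau(e)+\tau(f)$. We approximate $-\tau(e)$ with $x=\Lambda^2$ and $y=1$ if the class $-e$ contains a strong direction. If it does not, we use a double cap with $x=\Lambda$ and $y=\eta\Lambda^{\delta-1}$. At least one side has no strong direction, and its double cap with $x=y=\Lambda$ approximates $-\tau(f)$.

In each case, let $\Pi$ be the polygon circumscribed about the unit circle, in the new coordinates, whose sides in counterclockwise order have these directions. Consider the polygons $jp^{-1}\Pi$ for $1\le j\le p^{-4\gamma-1}$, and prolong their sides by the scaled length $\Lambda^{20}$. For each $j$, with probability at least $1/2$, there are walls along all sides. Consecutive walls then cross, and the others are far apart.

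Follow each wall until it first comes within $4m$ of the next, and pass to the next along a shortest segment. This gives a simple closed path around the origin. It is a wall if the third field has a center at a specified site beside each of the at most four junctions. These centers play the role of the keystones of \cite{GHS}.

Thus each $j$ succeeds with probability at least $(q/3)^4/2$, independently for different $j$. Since $p^{-4\gamma-1}q^4\to\infty$, some $j$ succeeds with high probability. Lemma~\ref{lem:wall} completes the proof, as the origin is unlikely to be within distance $\rho$ of a seed.
\end{proof}

\section{Reaching the origin}\label{sec:lb}

Now $h$ is arbitrary and $\lambda=c_*\Lambda^{-\delta}$, with $c_*$ a small constant. Rather than follow the growth, we study the boundary of the final configuration. We show that every long piece of it makes linear progress in a fixed direction, and so cannot enclose the origin.

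Let $D\ni0$ be an open convex polygon whose outer normals are the directions in $\cQ$. We take its sides very long compared with the range of the rules and the constants in Lemma~\ref{lem:help}. Let
$$Y=\bigcup\{x-D: x\text{ is never occupied}\}.$$
We choose the positions of the sides generically. Then, among the lines that support sides of the polygons $x-D$ with $x\in\bZ^2$, no two with opposite normals coincide and no three with distinct normals meet. Hence $\partial Y$ is a locally finite union of disjoint simple polygonal curves, whose edge lengths are bounded below. We orient these {\it boundary curves} with $Y$ on the left.

\begin{lemma}\label{lem:boundary}
There is a constant $R_0$ such that the following hold.
\begin{itemize}
\item[(a)] A left turn of a boundary curve is at a vertex of some $x-D$. Either $x$ is closed, or the normal turns across a stable gap of $\cQ$.
\item[(b)] Let $E$ be part of an edge with normal $v$, where $a(v)<\infty$, and let $E$ be farther than $R_0$ from all centers. Then some lattice line parallel to $E$ and within distance $R_0$ of it has no helped segment alongside $E$ that stays at distance $R_0$ from both ends of $E$.
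\end{itemize}
\end{lemma}

\begin{proof}
At a left turn $z$, the set $Y$ agrees locally with a single polygon $x-D$. So $x$ is a vertex of $z+\overline D$, and all other sites of $z+\overline D$ are eventually occupied. Now (Q1) gives (a).

Let $D_v$ be the closed side of $D$ with outer normal $v$. For every $z\in E$, the set $z+D$ is eventually occupied, while $z+D_v$ contains a site that is not. Take the lattice line containing $E+D_v$. By Lemma~\ref{lem:help}, a helped segment would lead to the occupation of all of some $z+D_v$. This proves (b).
\end{proof}

We lift the normal to a real angle along each curve. We divide the lifted directions of $\cQ$ into {\it blocks}, which are the maximal sets joined by stable gaps. By (a), the block of the normal can increase only at an obstacle. We will also use the fact that a simple arc that crosses a convex set from boundary to boundary has total turning between $-2\pi$ and $2\pi$.

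The next lemma is the first-moment bound for greedy paths, in the spirit of \cite{CGGK}.

\begin{lemma}\label{lem:greedy}
There is an absolute constant $\eta_0>0$ with the following property. Consider a random collection of objects, each with a location and a value, certain families of which are called compatible. For any unit squares $Q_1,\dots,Q_j$ of the standard tiling, suppose that
$$\mathbb E\sum\exp(\text{total value})\le\eta_0^j,$$
where the sum is over compatible $j$-tuples located in these squares. Fix a union of $n$ unit squares. With probability at least $1-1/n$, every compatible family in this union that lies within distance $1$ of a path of length $L$ has total value at most $L+2\log n$.
\end{lemma}

\begin{proof}
Order the family along the path. Then $L\ge\sum_i(\operatorname{dist}(Q_i,Q_{i+1})-2)$. The sum over all compatible tuples of $\exp(\text{total value}-\text{this lower bound})$ has expectation at most $n\sum_{j\ge1}(C\eta_0)^j\le n$. Apply Markov's inequality.
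\end{proof}

\begin{lemma}\label{lem:cases}
If $\cU$ is borderline and $\delta\ne4/3$, then one of the following holds.
\begin{itemize}
\item[(L1)] $\delta=1$ and $f\notin G_1$.
\item[(L2)] $\delta=5/4$. On an open side, no cap beginning at a direction of class $f$ contains a strong direction or a long backward direction.
\item[(L3)] $\delta=1$ and $f$ is on the axis. Only one side is open, and its class has no strong direction. The direction $-f$ ends a stable arc that belongs to the other side, and $a(-f)<\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $f\notin G_2$, we have $f\in G_1$ exactly when some side is open.

Suppose that $\cU$ is balanced or that $e$ is on the axis. The cap $[-e,e]$ shows that both sides are open and that $\pm e$ are not strong. A backward direction is within $\pi$ of a given direction of class $f$, on one side or the other. If there were a strong direction, we could choose one that is isolated or interior to an arc, and obtain a fast ladder. So there is none. Any backward direction then gives a ladder, and (L2) holds.

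Suppose that $f$ is on the axis and that some side is open. The class of an open side has no strong direction, since that would give a fast ladder. Consider the cap $[f,-f]$ on this side. If $-f$ is marginal, we get (L2). If $-f$ is strong, the absence of a fast ladder forces $a(-f)<\beta$. Then $-f$ is not isolated, and we get (L3).
\end{proof}

Next we choose some {\it front} classes and a {\it frame}. The frame is a rectangle in scaled coordinates, with side $\ell$ along $\tau(e)$ and other side $\Lambda$. It is a square when $e$ is not defined.
\begin{itemize}
\item In cases (D0) and (D1), the front classes are those in a closed semicircle that misses $G_1$ and $G_2$, respectively, and $\ell=\Lambda$.
\item In case (D2) with $\cU$ balanced, they are those in a closed semicircle without strong directions, and $\ell=\Lambda$.
\item In case (D2) with $\cU$ unbalanced, they are an axis direction $e$ with $\theta(e)=\beta$ and a class off the axis without strong directions. Here $\ell=\mu\Lambda$, for a large constant $\mu$.
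\item In the borderline case, they are $f$ and a side $e$ without strong directions, and $\ell=\Lambda^{3-\delta}$.
\end{itemize}
In {\it frame coordinates} the frame is a unit square. In each case there are a linear function $\psi$ of unit gradient in these coordinates, and a constant $c_1>0$ independent of $\mu$ and $c_*$, such that $\psi$ decreases at rate at least $c_1$ along every edge whose normal is hard and not in a front class.

\begin{prop}\label{prop:good}
Let $\eta>0$. We can choose $\mu$, $c_*$ and $N=N(p)\ge1$ so that for every point $y$ there is an event $\cG(y)$ as follows. It has probability at least $1-\eta$ for small $p$. It is determined within frame distance $10N$ of $y$, and it is preserved by adding seeds and deleting centers. On $\cG(y)$, within frame distance $4N$ of $y$:
\begin{itemize}
\item[(i)] along every boundary arc of frame length $L$, the increment of $\psi$ is at most $-c_1L/2+c_1N/8$;
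\item[(ii)] every closed counterclockwise boundary curve lies within a bounded lattice distance of a center.
\end{itemize}
If $\delta<2$, then $c_*$ need not depend on $\eta$.
\end{prop}

\begin{proof}
The event $\cG(y)$ is the intersection of the conditions imposed below, all within frame distance $8N$ of $y$. Each has the stated monotonicity. Call a scaled length {\it negligible} if it is at most $p\Lambda^{C}$. Let $\eta_1$ be a small constant, depending on $c_1$. For (i), it suffices to show that the edges in front classes have total frame length at most $C\eta_1L+\eta_1N$, and that the edges which are not hard have negligible total length. Our first condition holds with high probability.
\begin{itemize}
\item[(G1)] For each $v\in\cQ$ with $a(v)<\infty$, every lattice segment perpendicular to $v$ of length $C\Lambda p^{-a(v)}$ is helped.
\end{itemize}
By Lemma~\ref{lem:boundary}(b), away from obstacles a marginal edge has scaled length at most $C\Lambda$. A weak or unstable edge is negligible, and an unstable edge even has bounded length.

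\medskip\noindent{\it Step 1: the case $\delta=2$.}
Take $N$ to be a large constant. Then take $c_*$ so small that, with probability at least $1-\eta/2$, there are no centers. The block of the normal never increases, which gives (ii). Extend the arc until it closes up or crosses the ball of radius $5N$. The bound on its total turning shows that it has boundedly many edges with normals outside stable arcs. This proves (i), unless the front direction $e$ is drifting.

In that case, cut the lattice lines perpendicular to $e$ into pieces of length $\mu_1p^{-a(e)}$. Use coordinates in which a piece has unit length and distances along $e$ are divided by $2R_0$. For large $\mu_1$, Lemma~\ref{lem:greedy} applies to the unhelped pieces, with value $1/\eta_1$ each. So an arc of length $L'$ in these coordinates runs alongside at most $\eta_1L'+C\Lambda$ of them.

An edge with normal $e$ and length $l$ runs alongside at least $l-4$ unhelped pieces. Any two such edges are separated by an edge off the axis, whose length is bounded below. Hence their total length is at most $\eta_1L'+C\Lambda+CL'_{\rm off}$, where $L'_{\rm off}$ is the length of the edges off the axis. Since $a(e)=\beta-\alpha$, in frame coordinates this is at most $(\eta_1+C\mu_1/\mu)L+o(1)$. Choose $\mu$ large.

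\medskip
From now on $\delta<2$ and $N=\Lambda^{1/4}$. All stable arcs are shorter than $\pi$, since a stable semicircle would put all four classes in $G_2$. The next condition also holds with high probability.
\begin{itemize}
\item[(G2)] There are at most $\Lambda^{10}$ centers. For each $v\in\cQ$, no two of them are within scaled distance $p^{1/2}$ of a common line perpendicular to $v$.
\end{itemize}

\medskip\noindent{\it Step 2: turns.}
Fix a center $x$, and let $O\subset Y$ be the union of $x'-D$ over the sites $x'$ of its obstacle. This set is connected, and we may assume that it lies in $B(x,R_0)$. Fix a large constant $K$ and a much larger constant $R_1$. We ignore closed curves inside $B(x,R_1)$, for which (i) and (ii) are trivial.

Only boundedly many arcs crossing $B(x,R_1)$ touch $\overline O$. Their blocks increase only on $\partial O$, and their total turning is bounded. So they change block a bounded number of times, the bound being independent of $R_1$. Hence there is an $R\in[R_0,R_1/K]$ such that none of them changes block between the radii $R$ and $KR$.

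A {\it passage} is a boundary arc that crosses $B(x,KR)$ and touches $\overline O$. It consists of an incoming strand within one block, a middle part inside $B(x,CR)$, and an outgoing strand within one block. Both blocks are stable, since unstable edges are short. Let $\hat s$ and $\hat t$ be the normals of the chords of the two strands, lifted to the arcs spanned by their blocks. Let $\omega\in(0,2\pi)$ be the angle of the arc of $\partial B(x,KR)$ to the right of the passage.

Close the passage with the other arc of the circle, and use that the total turning is $2\pi$. The chords are radial up to an angle $O(1/K)$, so we obtain
\begin{equation}\label{eq:turn}
\hat t-\hat s=\omega-\pi+O(1/K).
\end{equation}
Call the passage a {\it turn} if its outgoing block is higher than its incoming block. Let $s$ be the top of the incoming block and $t$ the bottom of the outgoing one. For large $K$, \eqref{eq:turn} shows that $[s,t]$ is a cap and that $\omega>\pi$. Two passages at $x$ lie to the left of each other, since both touch $\overline O$. Their right-hand arcs are thus disjoint, and so each center carries at most one turn.

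\medskip\noindent{\it Step 3: links.}
A {\it link} is the part of a curve between consecutive turns. Outside passages, whose total length is negligible, the block never increases along a link. By (G2), the part of a link with a given lifted marginal normal comes near at most one obstacle, so its scaled length is at most $C\Lambda$. If this normal is the top of the preceding cap, or the bottom of the following cap, we call this part a {\it tied} edge. Other marginal edges are {\it free}.

For a center $x$, define $\xi(x)$ to be the least $j\ge1$ with the following property. For every marginal $v$, each lattice line perpendicular to $v$ and within distance $2R_1$ of $x$ is helped, on both sides of $x$, between the distances $4R_1$ and $jp^{-a(v)}$. A tied edge at $x$ has scaled length at most $C\xi(x)$.

For centers separated as in (G2), the contributions of a fixed $v$ are independent and have exponential tails. H\"older's inequality therefore gives
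\begin{equation}\label{eq:marks}
\mathbb E\exp\bigl(c(\xi(x_1)+\dots+\xi(x_n))\bigr)\le C^n.
\end{equation}

Consider a link whose normals have bounded range, and whose strong edges have negligible length. By (G2), it has edges with two transverse marginal normals. Give it {\it weight} $0$ if it has no free edges, weight $1$ if all its free edges are in one class, and weight $2$ otherwise. In scaled coordinates, the difference of its two centers $x,x'$ is within $C(\xi(x)+\xi(x'))$ of a set $S$. For weights $0$, $1$ and $2$, this set is the origin, one of finitely many segments of length $C\Lambda$, and the disc of radius $C\Lambda$, respectively.

A {\it chain} is a sequence of distinct centers, separated as in (G2), together with weights for which consecutive centers satisfy this condition. Use \eqref{eq:marks} and sum over the positions of the centers in turn. The expected number of chains with $n$ centers and total weight $W$ that start in a given frame is at most
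\begin{equation}\label{eq:chains}
C^n\lambda^n\,\ell\Lambda\cdot\Lambda^{W}.
\end{equation}
For several chains whose centers are all distinct and separated, the bounds multiply.

Define $n_0=2$ in case (D1) and when $\delta=4/3$, and $n_0=3$ when $\delta=5/4$. In these three cases, a {\it block chain} is a chain with $n\ge n_0$ and $W\le n-2$. For such chains, \eqref{eq:chains} is at most
$$(Cc_*)^n\,\Lambda^{-(\delta-1)n}\,\ell/\Lambda\le(Cc_*)^n.$$
Indeed, $\ell=\Lambda$ in case (D1), and $(\delta-1)n_0=2-\delta$ in the two fractional cases. For small $c_*$, the following conditions thus hold with high probability.
\begin{itemize}
\item[(G3)] When $n_0$ is defined, no chain has $n\ge3$ and $W\le n-3$.
\item[(G4)] When $\delta\ge1$, no chain has $n\ge C\log\Lambda$ and $W\le n$.
\item[(G5)] When $n_0$ is defined, disjoint block chains that start along a path of frame length $L$ have at most $\eta_1L+C\log\Lambda$ centers in total.
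\item[(G6)] The sum of $\xi$ over the centers along a path of frame length $L$ is at most $C\sqrt{\lambda\ell\Lambda}\,L+C\log\Lambda$.
\end{itemize}
For (G3), the expected number of such chains is $O(N^2/\Lambda)$. Condition (G5) is Lemma~\ref{lem:greedy} with the value $n/\eta_1$. Condition (G6) is the same lemma with the value $c\xi$, after a dilation of frame coordinates by $C\sqrt{\lambda\ell\Lambda}$.

\medskip\noindent{\it Step 4: the normal cannot climb past a front class.}
Let $f$ be a front class, but not the side $e$ in the borderline case. Then $f\notin G_2$. Fix a lift of this class, and let $f_-\le f_+$ be its extreme hard directions. A turn with cap $[s,t]$ has type $\sA$ if $s\ge f_+$, type $\sB$ if $t\le f_-$, and type $\sM$ otherwise.

If a cap of type $\sM$ contains a hard direction outside the class $f$, then $f_+$ or $f_-$ is long in it. As $f\notin G_2$, that direction must be a marginal endpoint of the cap. If $f\notin G_1$, there is no such direction. Recall that normals do not increase along a link, and that two transverse normals must occur in it. We deduce the following.
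\begin{itemize}
\item There is no link $\sB\sA$.
\item A link $\sM\sM$ has weight at most $1$.
\item A link $\sM\sA$ has weight $0$, and ends with a tied edge with normal $f_+$. In the borderline case, it can occur only if the upper side is open. The symmetric statements hold for $\sB\sM$.
\item If $f\notin G_1$, there are no links $\sM\sM$, $\sM\sA$ or $\sB\sM$.
\end{itemize}

It follows that no turn of type $\sB$ is followed, at any later time, by one of type $\sA$. For otherwise there would be a run $\sB\sM\cdots\sM\sA$. In cases (D0), (L1) and (L3), the last two items exclude this. In the other cases it is a chain with $W\le n-3$, contrary to (G3).

This argument also applies to a closed counterclockwise curve traversed repeatedly. No two caps in such a run differ by a nonzero multiple of $2\pi$, so its centers are still distinct. On such a curve the lifted normal tends to infinity, and so (ii) follows.

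Since the lift of $f$ was arbitrary, the lifted normal never rises by more than a constant along an arc. Extend the arc as in Step 1 and use the bound on total turning. We see that the lifted normal has bounded range. So only boundedly many lifts matter, and each link has boundedly many edges with normals outside stable arcs. In particular, the edges that are not hard have negligible total length.

\medskip\noindent{\it Step 5: turns of type $\sM$ are few.}
We claim that an arc of frame length $L$ has at most $\eta_1L+C\log\Lambda$ turns of type $\sM$. If $f\notin G_1$, it has at most one. In general, its word of types consists of three parts, any of which may be empty. The first is a word in $\sA,\sM$ that ends in $\sA$. The second is a run of $\sM$'s. The third is a word in $\sB,\sM$ that starts with $\sB$. The middle run has length at most $C\log\Lambda$, by (G4). The first and third parts are symmetric, so we treat the first.

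In case (D1), or if $\delta=4/3$, each maximal run of $\sM$'s together with the next $\sA$ is a block chain. The claim follows from (G5).

In case (L2), consider a turn of type $\sA$ that comes right after one of type $\sM$. Its cap begins at $f_+$, so it contains no strong direction and no long backward direction. The next link therefore has weight at most $1$ if it leads to an $\sA$, and at most $2$ if it leads to an $\sM$. Cut the word after each $\sA$ that follows an $\sA$, and discard an initial $\sA$. The pieces that contain an $\sM$ have the form
$$\sM\cdots\sM\sA\;\;\sM\cdots\sM\sA\;\;\cdots\;\;\sM\cdots\sM\sA\,\sA,$$
except that the last piece may lack its final $\sA$. In a complete piece, each link $\sM\sA$ of weight $0$ is followed by a link of weight at most $2$, and the last one by a link of weight at most $1$. So the piece is a block chain, and (G5) applies. Condition (G4) bounds the last piece.

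In case (L3), we may assume by symmetry that the upper side is the open one. We show by induction that every turn of type $\sA$ after the first $\sM$ has two properties. It is entered along a tied edge with normal $f$, and the link leaving it has negligible length in the block of $-f$.

By the induction hypothesis, the link entering such a turn has non-negligible length only in the class $f$ and in the upper side. By (G2), it ends with an edge $E$ that has normal $f$ and length at least $p^{1/2-\beta}/2$. The cap of the turn thus begins at $f$, and there is something to prove only if it ends at $-f$.

In that event, by \eqref{eq:turn}, the curve leaves $B(x,KR)$ to the left of $E$ and within distance $CR$ of it. As long as its normal stays in the block of $-f$, it moves monotonically toward the line of $E$. Edges with normal $-f$ are parallel to $E$. By (G1), they have length at most $C\Lambda p^{-a(-f)}\le C\Lambda p^{1-\beta}$. All other edges in this block approach the line at a rate bounded below. The curve cannot cross $E$, and $K$ is large. So it leaves the block after boundedly many edges, whose total length is negligible. This completes the induction.

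Consequently, between the first and the last $\sM$, links $\sA\sA$ have weight at most $1$. Each link $\sA\sM$ has weight at most $2$, and can be matched with an earlier link $\sM\sA$ of weight $0$. This whole stretch is a chain with $W\le n$, and (G4) proves the claim.

\medskip\noindent{\it Step 6: conclusion.}
For a given lift, free edges of class $f$ occur only in links next to a turn of type $\sM$, in at most one link $\sA\sB$, and in the two end pieces of the arc. Each of these contributes a bounded frame length. By Step 5, their total is at most $C\eta_1L+C\log\Lambda$.

A tied edge at $x$ has frame length at most $C\xi(x)/\Lambda$. Since $\lambda\ell\Lambda\le c_*\Lambda^2$, condition (G6) bounds the total by $C\sqrt{c_*}L+C\log\Lambda$.

In the borderline case the side $e$ remains. Each link has frame length at most $C\Lambda/\ell$ in this class, and (G6) also bounds the number of links. Since $\lambda\ell\Lambda=c_*(\ell/\Lambda)^2$, the total is again at most $C\sqrt{c_*}L+C\log\Lambda$. As $\log\Lambda=o(N)$, statement (i) follows for small $c_*$.
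\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
By monotonicity, it suffices to show that $\phi$ is close to $1$ when $\eta$ in Proposition~\ref{prop:good} is small. We work in frame coordinates. Tile the plane by squares of diameter $N$, and call a tile {\it good} if $\cG$ holds at its center and {\it bad} otherwise.

Divide a boundary arc into steps as follows. From a point in a good tile, run until the distance from that point is $N$. From a point in a bad tile, first run to the last visit to that tile, and then continue until the distance from the point of last visit is $N$. A complete step from a good tile decreases $\psi$ by at least $c_1N/4$. An incomplete final step from a good tile increases it by at most $c_1N/8$. Every step has displacement at most $2N$, and no bad tile is used twice. Hence an arc with $n$ steps and nonnegative increment of $\psi$ either consists of a single incomplete step, or uses at least $cn$ distinct bad tiles.

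Consider sequences of $n\ge1$ tiles that start within distance $CNn$ of the origin, make jumps of length at most $CN$, and contain at least $cn/2$ distinct bad tiles. Goodness is finitely dependent, so the expected number of such sequences, summed over $n$, tends to $0$ with $\eta$. Let $\cE$ be the event that there are none. It is preserved by adding seeds and deleting centers. The origin divides the line $\{\psi=0\}$ into two rays, and we have shown two facts.
\begin{itemize}
\item[(a)] On $\cE$, every boundary arc that joins the two rays lies within distance $2N$ of the origin.
\item[(b)] Almost surely there are only finitely many such sequences, and so $\psi$ runs from $+\infty$ to $-\infty$ along every infinite boundary curve.
\end{itemize}
By (b), the far part of one ray lies to the left of any infinite boundary curve, and the far part of the other lies to its right. The first ray is the same for all curves, and we call it the {\it back} ray.

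Call a site {\it exposed} if its lattice neighborhood of radius $2$ misses $\overline Y$ and is not surrounded by a closed boundary curve. Suppose that $\cE$ occurs, and that the ball of radius $3N$ about the origin is full of seeds and meets no obstacle. Then the origin is exposed, by (a). By the Harris inequality, this has positive probability. The configuration is mixing, so almost surely there are exposed sites arbitrarily far out and within lattice distance $1$ of the back ray. Let $z$ be a point of the ray next to such a site, farther than $2N$ from the origin.

Now assume that $\cE$ and $\cG(0)$ occur, and that no center is within scaled distance $p^{1/2}$ of the origin. The probability of this is close to $1$. If the origin is never occupied, then it belongs to $Y$. So some boundary curve has the origin on its left and $z$ on its right.

If this curve is infinite, then it meets the back ray beyond $z$, and it also meets the other ray. This contradicts (a). If it is closed, then it does not surround $z$, so it is counterclockwise and surrounds the origin. By (a), it lies within distance $2N$ of the origin, and this contradicts Proposition~\ref{prop:good}(ii). Hence the origin is eventually occupied.
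\end{proof}

\begin{thebibliography}{GHLS}
\bibitem[BBPS]{BBPS} P. Balister, B. Bollob\'as, M. Przykucki and P. Smith, Subcritical $\cU$-bootstrap percolation models have non-trivial phase transitions, {\it Trans. Amer. Math. Soc.} 368 (2016).
\bibitem[BDMS]{BDMS} B. Bollob\'as, H. Duminil-Copin, R. Morris and P. Smith, Universality for two-dimensional critical cellular automata, {\it Proc. London Math. Soc.} 126 (2023).
\bibitem[BSU]{BSU} B. Bollob\'as, P. Smith and A. Uzzell, Monotone cellular automata in a random environment, {\it Combin. Probab. Comput.} 24 (2015).
\bibitem[CGGK]{CGGK} J. T. Cox, A. Gandolfi, P. S. Griffin and H. Kesten, Greedy lattice animals I: upper bounds, {\it Ann. Appl. Probab.} 3 (1993).
\bibitem[DYZ]{DYZ} J. Ding, P. Yang and Z. Zhuang, Dynamical random field Ising model at zero temperature, arXiv:2410.20457.
\bibitem[Dur]{Dur} R. Durrett, Oriented percolation in two dimensions, {\it Ann. Probab.} 12 (1984).
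\bibitem[GH]{GH} J. Gravner and A. E. Holroyd, Polluted bootstrap percolation with threshold two in all dimensions, {\it Probab. Theory Related Fields} 175 (2019).
\bibitem[GHLS]{GHLS} J. Gravner, A. E. Holroyd, S. Lee and D. Sivakoff, Polluted modified bootstrap percolation, arXiv:2503.15746.
\bibitem[GHS]{GHS} J. Gravner, A. E. Holroyd and D. Sivakoff, Polluted bootstrap percolation in three dimensions, {\it Ann. Appl. Probab.} 31 (2021).
\bibitem[GM]{GM} J. Gravner and E. McDonald, Bootstrap percolation in a polluted environment, {\it J. Stat. Phys.} 87 (1997).
\bibitem[HM]{HM} I. Hartarsky and L. Mar\^ech\'e, Refined universality for critical KCM: lower bounds, arXiv:2011.06952; I. Hartarsky, Refined universality for critical KCM: upper bounds, arXiv:2104.02329.
\bibitem[LSS]{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey, Domination by product measures, {\it Ann. Probab.} 25 (1997).
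\end{thebibliography}

\end{document}
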